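\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[colorlinks,breaklinks]{hyperref}

\title[Stability conditions and canonical bases]{Stability conditions and the action of the Weyl group on canonical bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\hreg}{\fh^{\mathrm{reg}}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bk}{\boldsymbol{\kappa}}
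\newcommand{\ii}{\mathrm{i}}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\cone}{cone}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{Example}[equation]{Example}

\begin{document}

\begin{abstract}
We show that the braid group action on a categorical representation is the monodromy of a holomorphic family of Bridgeland stability conditions, defined over the whole complement of the root hyperplanes. We prove this, in any characteristic, for the cyclotomic KLR algebras of all irreducible representations of $\fsl_n$. In the other simply-laced types we prove it for tensor products of minuscule representations and for their Cartan components. The central charge is explicit. As a consequence, each regular element of the Weyl group permutes the stable objects of a stability condition, with no lower-order terms. This applies to the long cycle acting on a Specht module of any shape.\\
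\smallskip\noindent
{\bf Keywords.} Weyl groups, canonical bases, categorification, stability conditions
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Set-up}
Let $\fg$ be a simply-laced simple Lie algebra with Weyl group $W$ and Cartan subalgebra $\fh$. Write $\hreg\subset\fh$ for the complement of the root hyperplanes. If $\cC$ is a categorical representation of $\fg$, its simple objects give a canonical basis of the underlying representation, and the Rickard complexes $\Theta_i$ of Chuang and Rouquier \cite{CR} lift the simple reflections to $D^b(\cC)$.

Gossow and Yacobi \cite{GY} proved that a separable element $w\in W$ permutes the basis of the zero weight space up to lower-order terms. The reason is that $\Theta_w$ is a perverse equivalence, which for the longest element is a theorem of Halacheva, Licata, Losev and Yacobi \cite{HLLY}. The resulting cactus group actions have been studied further, most recently in \cite{DP}. However, the filtration changes with $w$, the lower-order terms are discarded, and most elements are not separable. One would like a single structure which accounts for all of the Rickard complexes at once.

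\begin{Question}\label{quest}
Is there a holomorphic family of stability conditions on $D^b(\cC)$, parametrised by the universal cover of $\hreg$, whose monodromy is given by the Rickard complexes?
\end{Question}

Such families were found by Thomas \cite{Th} and Bridgeland \cite{Br09} for Kleinian singularities, where the central charge is linear. Anno, Bezrukavnikov and Mirkovi\'c \cite{ABM} considered central charges of higher degree. They introduced real variations of stability conditions, in which the hearts of adjacent real chambers differ by a perverse equivalence, as a shadow of the expected complex family. The difficulty in Question \ref{quest} lies far from the real locus. There one has no description of the hearts, and one must show that no stable object becomes massless.

\subsection{The symmetric group}
Let $\cL(\la)=\bigoplus_\mu\cL(\la)_\mu$ be the category of finite-dimensional modules over the cyclotomic KLR algebras of highest weight $\la$, over an algebraically closed field. For $X\in\cL(\la)_\mu$ and $n=\hgt(\la-\mu)$ put
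\begin{equation}\label{eq:BKK}
Z_x(X)=\sum_{i_1,\dots,i_n}\frac{\dim \sE_{i_n}\cdots\sE_{i_1}X}{\alpha_{i_1}(x)\,(\alpha_{i_1}+\alpha_{i_2})(x)\cdots(\alpha_{i_1}+\dots+\alpha_{i_n})(x)}.
\end{equation}
This is the rational function of Baumann, Kamnitzer and Knutson \cite{BKK}, and it is regular on $\hreg$. It is positive on the real dominant chamber $C$. Thus for $x\in C$ there is a \emph{standard} stability condition with central charge $Z_x$, in which every module is semistable of phase $0$. Let $\widetilde{\fh}$ be the universal cover of $\hreg$, based at $C$.

\begin{Theorem}\label{thm:1}
Let $\fg=\fsl_n$, let $\la$ be any dominant weight and let $\mu$ be any weight. There is a unique holomorphic map
\[\sigma:\widetilde{\fh}\longrightarrow\Stab\big(D^b(\cL(\la)_\mu)\big)\]
with central charge \eqref{eq:BKK} which is standard on $C$. Its continuation along a half-turn around $\alpha_i=0$ is, up to the action of $\CC$, the image under $\Theta_i^{\pm1}$ of the family for $s_i\mu$.
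\end{Theorem}

When $\la$ is a partition of $n$, the category $\cL(\la)_0$ categorifies the Specht module $S^\la$, and in characteristic zero its simple objects give the Kazhdan--Lusztig basis \cite[Section 5]{GY}. Rhoades \cite{Rh} proved that the long cycle permutes this basis up to sign if $\la$ is a rectangle. For other shapes there are lower-order terms \cite{GY}. These disappear if we move from $C$ to an eigenvector of the long cycle, and replace simple objects by stable objects.

\begin{Corollary}\label{cor:cycle}
For every partition $\la$ of $n$ there is a stability condition on $D^b(\cL(\la)_0)$ whose stable objects are permuted by a lift of the long cycle. This lift adds $2\hgt(\la)/n$ to every phase.
\end{Corollary}

The classes of the stable objects span $S^\la$, but in general they are not linearly independent (cf.\ Example \ref{ex:sl3}).

\subsection{Other Weyl groups}
Now let $\fg$ be of any simply-laced type, and let $\omega_1,\dots,\omega_r$ be minuscule weights. Webster \cite{We} has categorified $L(\omega_1)\otimes\dots\otimes L(\omega_r)$. To real numbers $c_1<\dots<c_r$ we attach an exponential central charge \eqref{eq:Z} on his category.

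\begin{Theorem}\label{thm:2}
The statement of Theorem \ref{thm:1} holds for
\begin{enumerate}
\item Webster's categorification of $L(\omega_1)\otimes\dots\otimes L(\omega_r)$, with central charge \eqref{eq:Z};
\item the category $\cL(\la)$ for $\la=\omega_1+\dots+\omega_r$, with central charge \eqref{eq:BKK}.
\end{enumerate}
\end{Theorem}

In type A all fundamental weights are minuscule, so (2) contains Theorem \ref{thm:1}. Corollary \ref{cor:cycle} extends to all regular elements of $W$ (Theorem \ref{thm:regular}). We do not settle Question \ref{quest} when $\la$ is not a sum of minuscule weights, and in particular not in type $E_8$. For such $\la$ we construct the family only near the real chambers and their walls (Proposition \ref{prop:wall}).

\subsection{Methodology}
The constant in the support property satisfies a maximum principle along holomorphic discs. As in the classical continuity principle of several complex variables, a disc of stability conditions can therefore be deformed for as long as its boundary can. We keep the boundary in regions where perverse hearts describe everything explicitly.

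It remains to find one disc to start from. The charge \eqref{eq:BKK} has no parameter to vary, but the tensor product has. As $c_r\to\infty$ the last factor separates from the others, and we fill a disc by induction on $r$. We then bring $c_r$ back. Finally we let $x\to0$, so that everything outside the Cartan component becomes massless, and we pass to the quotient category $\cL(\la)$.

Perverse hearts are taken from Chuang and Rouquier \cite{CR2}, and Lemma \ref{lem:gap} is an instance of the gluing of Collins and Polishchuk \cite{CP}. The idea that a massless limit should give a stability condition on a quotient is due to Bolognese \cite{Bo} and to Broomhead, Pauksztello, Ploog and Woolf \cite{BPPW}. Exponential integrals appear as central charges for categories related to Webster's in the work of Aganagic \cite{Ag}.

\subsection{Organisation of paper}
Section \ref{sec:2} collects the results on categorical representations that we use, and defines the central charges. Section \ref{sec:3} proves the maximum principle and reduces Theorem \ref{thm:2} to a statement about one tube domain. Section \ref{sec:4} treats tensor products. Section \ref{sec:5} treats irreducible representations and regular elements.

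\section{Representations, categorifications and charges}\label{sec:2}

\subsection{Basic objects}
Let $e_i,f_i,h_i$ ($i\in I$) be Chevalley generators. Put $\mu_i=\langle h_i,\mu\rangle$ and $\dot s_i=\exp(e_i)\exp(-f_i)\exp(e_i)$. We write $\ii=\sqrt{-1}$. Let $C_i$ be the open wall of $C$ on which $\alpha_i$ vanishes, and let
\[\cT=\fh_\RR+\ii C\subset\hreg\]
be the \emph{tube}. For a word $\bi=(i_1,\dots,i_n)$ put $e_\bi=e_{i_n}\cdots e_{i_1}$ and $\beta_k=\alpha_{i_1}+\dots+\alpha_{i_k}$.

\subsection{Prior results}
Our categorical representations have finitely many nonzero weight categories, each of which is the category of finite-dimensional modules over a finite-dimensional algebra. For a nonzero object $X$ let $\ve_i(X)=\max\{n\mid\sE_i^nX\neq0\}$. We use the following facts from \cite[Sections 5--6]{CR} and \cite[Section 3, Theorem 6.8]{HLLY}.

\begin{enumerate}
\item[(C1)] The simple objects form a normal crystal. If $L$ is simple and $n=\ve_i(L)$, then every composition factor of $\sE_i^nL$ is $\tilde e_i^{\,n}L$. Let $\la_L$ be the highest weight of the component containing $L$. For each $k$, the simples with $\hgt(\la_L)\le k$ generate a Serre subrepresentation.
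\item[(C2)] The equivalence $\Theta_i:D^b(\cC_{s_i\mu})\to D^b(\cC_\mu)$ respects Serre subrepresentations and induces $\pm\dot s_i$, with a sign depending only on $\mu_i$. It is perverse: it takes the standard heart to the perverse heart (Section \ref{sec:perverse}) for the filtration by $\ve_i$ and the perversity $\ve_i+d$, where $d$ depends only on $\mu_i$. If $\mu=0$, the sign is $+$ and $d=0$.
\end{enumerate}

The category $\cL(\la)$ categorifies $L(\la)$ \cite{KK,We}. Now let $V_j=L(\omega_j)$ be minuscule, with its basis of weight vectors $v_\kappa$, on which $e_i$ and $f_i$ act by matrices with entries $0$ and $1$. Let $\cC$ be Webster's category for $\omega_1,\dots,\omega_r$, and let $\cC'$ be the one for $\omega_1,\dots,\omega_{r-1}$. The next facts are from \cite[Sections 4--5]{We}; see also \cite{LW}.

\begin{enumerate}
\item[(T1)] $\cC$ categorifies $V_1\otimes\dots\otimes V_r$, and $\cC_\mu$ is a highest weight category. Its standard objects $\Delta(\bk)$, for $\bk=(\kappa_1,\dots,\kappa_r)$ with sum $\mu$, have classes $v_{\kappa_1}\otimes\dots\otimes v_{\kappa_r}$. The order is given by $\bk'\le\bk$ if $\kappa'_j+\dots+\kappa'_r\le\kappa_j+\dots+\kappa_r$ for all $j$.
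\item[(T2)] The subquotient of $\cC_\mu$ on the labels with $\kappa_r=\kappa$ is $\cC'_{\mu-\kappa}$. Its standardisation and costandardisation functors $\Delta_\kappa,\nabla_\kappa$ are exact, and $[\Delta_\kappa X]=[\nabla_\kappa X]=[X]\otimes v_\kappa$. For $L'$ simple we write $L(\kappa,L')$ for the simple head of $\Delta_\kappa L'$.
\item[(T3)] Let $\la=\sum_j\omega_j$. Multiplication by an idempotent is a quotient functor $q:\cC\to\cL(\la)$ which commutes with the $\sE_i$ and $\sF_i$.
\end{enumerate}

\subsection{Central charges}

\begin{Definition}
A \emph{charge} for a categorical representation is a holomorphic family $Z_x$ \emph{(}$x\in\hreg$\emph{)} of linear forms on its Grothendieck group, with the following properties.
\begin{enumerate}
\item[(Z1)] $Z_x(L)>0$ for $x\in C$ and $L$ simple.
\item[(Z2)] $\alpha_i(x)^{\ve_i(L)}Z_x(L)$ is holomorphic near $C_i$ and positive on $C_i$.
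\item[(Z3)] $Z_x(v)=\alpha_i(x)^{\mu_i}Z_{s_ix}(\dot s_iv)$ for $v$ of weight $\mu$.
\end{enumerate}
\end{Definition}

Following \cite{BKK}, for $x\in\hreg$ let $n_x$ be the unique element of the positive unipotent subgroup which conjugates $x$ to $x-\sum_ie_i$. It is regular in $x$. Solving $[x,n_x]=(\sum_ie_i)n_x$ gives
\[n_x=\sum_\bi\frac{e_\bi}{\beta_1(x)\cdots\beta_n(x)}.\]
Let $v^*$ denote the coefficient of the highest weight vector. Then \eqref{eq:BKK} is $v^*(n_x[X])$. On Webster's category we define
\begin{equation}\label{eq:Z}
Z_x(v_{\kappa_1}\otimes\dots\otimes v_{\kappa_r})=\prod_{j=1}^rm_{\kappa_j}(x)\,e^{c_j\kappa_j(x)},\qquad m_\kappa(x)=v^*(n_xv_\kappa).
\end{equation}

\begin{Lemma}\label{lem:charge}
Formulas \eqref{eq:BKK} (for any $\la$) and \eqref{eq:Z} define charges. For each $p\in C_i$ there is a linear form $\chi_p$ such that, if $e_i^{n+1}v=0$, then $\alpha_i(x)^nZ_x(v)$ is holomorphic at $p$ with value $\chi_p(e_i^nv)/n!$.
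\end{Lemma}

\begin{proof}
We treat \eqref{eq:Z}; the argument for \eqref{eq:BKK} is the same, with $r=1$ and $c_1=0$. For $a<b$ consider the group element
\[A(a,b)=\sum_\bi e_\bi\int_{a<t_n<\dots<t_1<b}e^{-\sum_kt_k\alpha_{i_k}(x)}\,dt.\]
We have $A(a,b)A(b,c)=A(a,c)$, and $A(c,\infty)=e^{-cx}n_xe^{cx}$ for $x\in C$. Let $\pi_j$ apply $v^*$ to the last factor of $V_1\otimes\dots\otimes V_j$. For $v$ of weight $\mu$ it follows that
\begin{equation}\label{eq:psi}
Z_x(v)=e^{c_r\mu(x)}\sum_\bi\frac{\psi_x(e_\bi v)}{\beta_1(x)\cdots\beta_n(x)},
\end{equation}
where $\psi_x=e^{\sum_jc_j\omega_j(x)}\,\pi_1A(c_1,c_2)\pi_2\cdots A(c_{r-1},c_r)\pi_r\,e^{-c_rx}$ is entire in $x$.

By (T2), each $\pi_j$ comes from an exact quotient functor. So for real $x$ the form $\psi_x$ is nonnegative on objects. A nonzero highest weight vector of a tensor product is not killed by $\pi_j$. By induction on $r$, therefore, $\psi_x$ is positive on each nonzero object killed by all the $\sE_i$. This gives (Z1). The term $\bi$ of \eqref{eq:psi} has a pole along $C_i$ whose order is the number of initial letters $i$ in $\bi$. This gives (Z2), and also the last claim, with $\chi_p$ the sum \eqref{eq:psi} at $p$ over the words which do not begin with $i$.

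For (Z3), put $\alpha=\alpha_i(x)$. The element $\exp(-\alpha f_i)$ conjugates $x-\sum_je_j$ to $s_ix-\sum_je_j$. Hence $n_{s_ix}^{-1}\exp(-\alpha f_i)n_x$ conjugates $x$ to $s_ix$, and so lies in the Levi subgroup attached to $i$. Projecting to this subgroup, we find that it equals
\[\exp(e_i/\alpha)\exp(-\alpha f_i)\exp(e_i/\alpha)=\alpha^{-h_i}\dot s_i.\]
Since $v^*\exp(-\alpha f_i)=v^*$, we obtain (Z3) in each tensor factor.
\end{proof}

In particular (Z1) and (Z3) show that $1/m_\kappa$ is the product of the positive roots $\beta$ with $\langle\beta^\vee,\kappa\rangle=-1$.

\section{Stability conditions}\label{sec:3}

\subsection{Definition and properties}
Let $\cA$ be the category of modules over a finite-dimensional algebra, and let $D=D^b(\cA)$. Write $\ell(X)$ for the total length of the cohomology of $X\in D$. A stability condition $\sigma=(Z,\cP)$ is meant in the sense of Bridgeland \cite{Br07}, and $\Stab(D)$ denotes the connected component containing the standard ones. If $X$ has Harder--Narasimhan (HN) factors $X_j$ of phases $\phi_j$, put
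\[m_\tau(X)=\sum_j|Z(X_j)|e^{\tau\phi_j}\qquad(\tau\in\RR).\]
Thus $m_0$ is the mass. We use the following facts.

\begin{enumerate}
\item[(S1)] The map $\sigma\mapsto Z\in\Hom(K_0(D),\CC)$ is a local homeomorphism. The mass is comparable with $\ell$, and $\cP$ is at bounded distance from the standard slicing, locally uniformly in $\sigma$. If $\eta<1/8$ and $\sup|Z'(X)/Z(X)-1|<\sin\pi\eta$, the supremum being over semistable $X$, then $\sigma$ deforms to $Z'$ and phases move by less than $\eta$ \cite[Sections 6--8]{Br07}.
\item[(S2)] Stability of an object is an open condition. If $\sigma_n\to\sigma$ and the $X_n$ are $\sigma_n$-semistable of a fixed class, then $X_n$ is $\sigma$-semistable for large $n$ \cite[Section 3]{BM}.
\item[(S3)] Each $m_\tau$ is subadditive on exact triangles \cite[Section 3]{Ik}.
\end{enumerate}

A \emph{lift} of a continuous family of central charges is a continuous family of stability conditions with these central charges. Two lifts over a connected space which agree at one point agree everywhere. We use this without comment. \emph{Rotation} by $\zeta\in\CC$ multiplies $Z$ by $e^\zeta$ and adds $\im\zeta/\pi$ to all phases.

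\subsection{A maximum principle}
Let $B\subset\CC$ be the closure of a bounded domain.

\begin{Lemma}\label{lem:max}
Let $\sigma_t$ $(t\in B)$ be a lift of a family $Z_t$ which is holomorphic inside $B$. Let $\ell'(X)$ count the composition factors of $H^*(X)$ which lie in a given nonempty set of simples. Then
\[\sup\big\{\ell'(X)/|Z_t(X)|\;:\;X\text{ is $\sigma_t$-semistable}\big\}\]
is bounded on $B$ by its supremum on $\partial B$.
\end{Lemma}

\begin{proof}
Fix $\eta>0$ and let $u(t)$ be the supremum of $\ell'(X)/|Z_t(X)|^{1+\eta}$ over $\sigma_t$-semistable $X$. By (S1) this ratio tends to $0$ as $\ell(X)\to\infty$, so only finitely many pairs $([X],\ell'(X))$ matter. Thus the supremum is attained, and $u$ is upper semicontinuous by (S2). Since $\ell'$ is subadditive, the supremum is attained at a stable object.

Suppose that $u$ takes its maximum at an interior point $t_0$, at the stable object $X$. Then $X$ is stable near $t_0$, so $|Z_t(X)|$ has a nonzero local minimum at $t_0$ and is locally constant. The set where $u$ is maximal is therefore open and closed in the interior, and it meets $\partial B$. Let $\eta\to0$, noting that masses of nonzero objects are bounded below on $B$.
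\end{proof}

\begin{Corollary}\label{cor:cont}
Let $Z_{s,t}$ be continuous on $[0,1]\times B$ and holomorphic in $t$ inside $B$. Any lift over $(\{0\}\times B)\cup([0,1]\times\partial B)$ extends to $[0,1]\times B$.
\end{Corollary}

\begin{proof}
The ratio $\ell/|Z|$ is bounded on semistable objects over $[0,1]\times\partial B$. If the lift exists on $\{s\}\times B$, it satisfies the same bound there. By (S1) it extends to $[s,s+s_0]\times B$, with $s_0>0$ independent of $s$.
\end{proof}

\subsection{Perverse hearts}\label{sec:perverse}
An ordered partition of the simple objects defines a Serre filtration $\cA_1\subset\cA_2\subset\dots\subset\cA$. Let $D_k\subset D$ consist of the complexes with cohomology in $\cA_k$. We call $D_k/D_{k-1}$ the $k$th \emph{layer}. A t-structure is \emph{compatible} with the filtration if it induces t-structures on the $D_k$ and on the layers.

For a compatible t-structure, an object $X\in D_k$ lies in $D^{\le0}$ if and only if its image in the $k$th layer does and $\Hom(X,D_{k-1}\cap D^{>0})=0$. Write $\cH\le\cH'$ if the aisle $D^{\le0}$ of the heart $\cH'$ is contained in that of $\cH$. By induction on $k$, this relation between compatible hearts can be checked on the layers.

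For each integer function $p$ on the layers there is thus at most one compatible heart $\cA^p$ which induces $(\cA_k/\cA_{k-1})[p(k)]$ on the $k$th layer. It exists and has finite length. Indeed, tilting a compatible heart $\cH$ at its Serre subcategory $\cH\cap D_k$ changes $p$ by $\pm1$ on the first $k$ layers. Such a tilt is a silting mutation, so it preserves finite length \cite{AI,KY}. We call $\cA^p$ a \emph{perverse heart}. It has one simple object $X_L^p$ for each simple $L\in\cA$. If $L$ is in the $k$th layer, then $X_L^p\in D_k$ and its image in that layer is $L[p(k)]$.

The next lemma constructs stability conditions from approximate phases.

\begin{Lemma}\label{lem:model}
Let $Z_u$ be a continuous family of central charges, and fix a filtration and an integer $N$. Suppose we are given sets $\Phi(u)\subset\RR/\ZZ$ of at most $N$ \emph{model phases}, with closed graph, and for each $\phi\notin\Phi(u)$ a perverse heart $\cH(u,\phi)$ for some refinement of the filtration. Assume:
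\begin{enumerate}
\item $\cH(u,\phi)$ is locally constant, increases with $\phi$, and $\cH(u,\phi+1)=\cH(u,\phi)[1]$.
\item If $\mathrm{dist}(\phi,\Phi(u))>1/3N$ and $X\in\cH(u,\phi)$ is simple, then $Z_u(X)\ne0$, and its argument is within $\pi/4N$ of $\pi\theta$ for some model phase $\theta\in(\phi,\phi+1)$.
\end{enumerate}
Then $Z_u$ has a lift with $\cP_u(\phi,\phi+1]=\cH(u,\phi)$ for all $\phi$ as in \emph{(2)}.
\end{Lemma}

\begin{proof}
For each $u$ some $\phi$ is as in (2). The heart $\cH=\cH(u,\phi)$ has finite length and $Z_u$ maps its simples into the open half-plane of phases $(\phi,\phi+1)$. This defines a stability condition, which varies continuously near $u$.

Let $\phi'\in(\phi,\phi+1)$ be another choice. We argue as in \cite[Lemma 8.11]{BMS}. Both $\cP_u(\phi',\phi'+1]$ and $\cH(u,\phi')$ are tilts of $\cH$, say at torsion pairs $(T,F)$ and $(T',F')$. Nonzero objects of $T$ and $T'$ have phase greater than $\phi'$, and those of $F$ and $F'$ do not. Hence $T\cap F'=T'\cap F=0$, so $T=T'$ and the two stability conditions agree.
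\end{proof}

Usually each layer has a single continuous model phase $\theta_k(u)$. We then take $\cH(u,\phi)=\cA^p$ with $\theta_k(u)+p(k)\in(\phi,\phi+1)$, and (1) is automatic. If all $\theta_k(u)$ vanish and $Z_u$ is positive, the lift is standard at $u$. If the $\theta_k$ are bounded, only finitely many hearts occur up to shift. In all cases the simples lie in a sector of angle at most $\pi-\pi/6N$. So if a semistable object $X\in\cH(u,\phi)$ has composition factors $X_j$ in this heart, then
\begin{equation}\label{eq:sector}
\sum_j|Z_u(X_j)|\le|Z_u(X)|/\sin(\pi/12N).
\end{equation}

\subsection{Crossing walls}
Let $Z$ be a charge for a categorical representation $\cC$. The standard stability conditions on $C$ extend to a neighbourhood of $C$, and we call this the \emph{standard lift}. If $\sigma$ is a lift for the weight $s_i\mu$, then by (C2) and (Z3) the family $x\mapsto\Theta_i\sigma_{s_ix}$, rotated by a branch of $\log(\pm\alpha_i(x)^{\mu_i})$, is a lift for $\mu$. We refer to composites of these operations and their inverses as \emph{transport}.

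\begin{Proposition}\label{prop:wall}
Near $p\in C_i$, the standard lift extends over $\{\alpha_i\ne0,\ 0\le\arg\alpha_i\le\pi\}$, with slicings at bounded distance from the standard one. On $s_iC$ it is the transport of a standard lift by $\Theta_i$. The opposite half-turn gives $\Theta_i^{-1}$. For \eqref{eq:Z}, the neighbourhood can be chosen locally uniformly in the $c_j$.
\end{Proposition}

\begin{proof}
Filter by $\ve_i$, and give the layer $\ve_i=n$ the model phase $-n\arg\alpha_i(x)/\pi$. The class of $X_L^p$ is $\pm[L]$ plus simples with smaller $\ve_i$. By (Z2), Lemma \ref{lem:model} applies near the wall. When $\arg\alpha_i=\pi$ the heart is the perverse heart with perversity $\ve_i$, which is identified by (C2). The last half-turn is the reverse of the first one for $s_i\mu$.
\end{proof}

Suppose that the standard lift extends over $\cT$. Every chamber is reached from $C$ by crossing walls $\beta=0$ from the side $\beta>0$, with $\beta$ a positive root, and $\im\beta>0$ on $\cT$. So the lift extends to each real chamber as a transported standard lift. Near a real point lying on exactly one hyperplane, it is a transport of the lift in Proposition \ref{prop:wall}.

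\begin{Proposition}\label{prop:tube}
If the standard lift extends over $\cT$ for every $\mu$, then it extends over $\widetilde\fh$.
\end{Proposition}

\begin{proof}
We first extend it to $\ol\cT\cap\hreg$. Let $x^*$ be a point of this set, and let $J=\{j\mid\im\alpha_j(x^*)=0\}$. Define $u\in\fh_\RR$ by $\alpha_j(u)=1$ for $j\in J$ and $\alpha_k(u)=0$ otherwise. Put
\[Y=\{x\mid\alpha_j(x)=\alpha_j(x^*)\text{ for }j\in J,\ \im\alpha_k(x)>0\text{ for }k\notin J\}\subset\hreg.\]
For $x\in Y$, let $R(x)$ be the largest $R\le2$ such that the disc $x+\ii u+\zeta u$, $|\zeta|<R$, lies in $\hreg$ and the lift extends over it. Then $R\ge1$, and $R$ is lower semicontinuous.

Let $f$ be holomorphic near a closed disc in $Y$, with $|e^f|\le R$ on its boundary. For $|\zeta|<1$ and $0\le s\le1$, consider the discs $x\mapsto x+\ii u+s\zeta e^{f(x)}u$. They lie in $\hreg$, by the maximum principle for the functions $e^{f(x)}/\beta(x+\ii u)$. Corollary \ref{cor:cont} shows that they lift, so $|e^f|\le R$ inside as well. Thus $\log R\ge0$ is superharmonic on complex lines in the convex set $Y$. The closure of $Y$ contains a regular real point $x_1$, and $R>1$ near $x_1$. Hence $R(x^*)>1$, and the lift extends to $x^*$.

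The germ of this lift at $w^{-1}C$ is a transported standard lift. Transporting back, we see that standard lifts extend over every closed tube $w\ol\cT\cap\hreg$. If such a tube contains $x^*$, then it contains $Y$ and $x_1$, and the germ at $x_1$ is a transported standard lift. So the germ at $x^*$ extends over every closed tube containing $x^*$, and the extension is again a transport of a lift over $\ol\cT\cap\hreg$. We can therefore continue along all piecewise linear paths, and the monodromy theorem applies.
\end{proof}

By Propositions \ref{prop:wall} and \ref{prop:tube}, Theorem \ref{thm:2} follows once the standard lifts extend over $\cT$.

\section{Tensor product representations}\label{sec:4}

In this section $\cC$ is Webster's category. We prove Theorem \ref{thm:2}(1) by induction on $r$. If $r=1$, each nonzero weight category is the category of vector spaces and there is nothing to prove. Let $r>1$, and let $\sigma'$ be the lifts over $\cT$ of the charge $Z'$ of $\cC'$. We fix $c_1,\dots,c_{r-1}$ and let $M=c_r$ vary in $[M_0,\infty)$, where $M_0>c_{r-1}$. By definition
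\begin{equation}\label{eq:factor}
Z_x(u\otimes v_\kappa)=Z'_x(u)\,m_\kappa(x)\,e^{M\kappa(x)}.
\end{equation}

\subsection{Gluing along standard objects}
Consider a filtration of $\cC_\mu$ by ideals of the poset in (T1). Its layers embed in $D^b(\cC_\mu)$ by standardisation functors $j_{k!}$, with right adjoints $j_k^!$, and compatible t-structures are obtained by gluing \cite[Section 1.4]{BBD}. The simple object extending a simple object $Y$ of the heart of the $k$th layer is computed as follows. Start with $X=j_{k!}Y$, and for $l=k-1,k-2,\dots$ make the replacement
\begin{equation}\label{eq:recipe}
X\rightsquigarrow\cone\big(j_{l!}\,\tau^{\le0}j_l^!X\to X\big).
\end{equation}
Here the truncation is for the t-structure on the $l$th layer.

\begin{Lemma}\label{lem:delta}
There is a constant $K$, depending only on $\cC_\mu$, with the following property. Let $Z_u$ be a family of central charges, and let $\theta_{\bk}$ be continuous branches of $\arg Z_u(\Delta(\bk))/\pi$. Suppose that at each $u$ one of the following holds:
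\begin{enumerate}
\item $|Z_u(\Delta(\bk))|\ge K|Z_u(\Delta(\bk'))|$ for all $\bk'<\bk$;
\item $\theta_{\bk}\ge\theta_{\bk'}+1$ for all $\bk'<\bk$.
\end{enumerate}
Then the model phases $\theta_{\bk}$ define a lift of $Z_u$.
\end{Lemma}

\begin{proof}
Refine the order to a total order. Since $\Hom^*(\Delta(\bk'),\Delta(\bk))=0$ unless $\bk'\le\bk$, \eqref{eq:recipe} shows that the class of $X^p_{\bk}$ is $\pm[\Delta(\bk)]$ plus a combination of the $[\Delta(\bk')]$ with $\bk'<\bk$. It also shows that the coefficients are bounded independently of $p$. This verifies Lemma \ref{lem:model}(2) in case (1). In case (2) we have $p(\bk')>p(\bk)$ for $\bk'<\bk$. All truncations in \eqref{eq:recipe} then vanish, so $X_{\bk}^p=\Delta(\bk)[p(\bk)]$.
\end{proof}

\begin{Lemma}\label{lem:gap}
Let $U\subset\cT$ be a set on which the slicings of $\sigma'$ are at bounded distance from the standard ones. There is $h>0$ such that $Z$ has a lift $\sigma^\infty$ over
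\[\{(M,x)\mid x\in U,\ M\im\alpha_i(x)\ge h\text{ for all }i\}.\]
Its slices are the direct sums over $\kappa$ of the images under $\Delta_\kappa$ of the slices of $\sigma'_x$, rotated by $\log m_\kappa(x)+M\kappa(x)$.
\end{Lemma}

\begin{proof}
We take the branch of $\log m_\kappa$ which is real on $C$; its imaginary part is bounded on $\cT$. Suppose that $\sigma'$-semistable objects of phase $\phi$ have cohomology in degrees within $b$ of $-\phi$. For large $h$, the rotation attached to $\kappa$ adds at least $2b+2$ more to phases than the one attached to any $\kappa'<\kappa$.

Let $X,Y$ be semistable, let $\kappa'\neq\kappa$, and suppose that $\Hom(\Delta_{\kappa'}X,\Delta_\kappa Y)\ne0$. Then $\kappa'<\kappa$. Since the functors are exact, the rotated phase of $Y$ exceeds that of $X$ by at least $2$. So the images of the rotated hearts have no morphisms of degree at most $1$ between them. Their direct sum is therefore the glued heart, and it inherits HN filtrations and the support property. The central charge is \eqref{eq:factor}.
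\end{proof}

We will see in Proposition \ref{prop:disc} that $\sigma^\infty$ lies in the standard component.

\subsection{Strings}\label{sec:strings}
Fix $i\in I$ and omit it from the notation. The weights of $V_r$ fall into $\alpha$-strings of length one or two. Let $p\in C_i$ be a point at which distinct strings take distinct values, and order the strings by these values. This filters $\cC$ by Serre subcategories which are stable under $\sE$ and $\sF$ and which come from ideals of the poset.

We divide the simples of each string into \emph{blocks}, ordered by an index $n\ge0$. For a string $\{\kappa\}$, block $n$ consists of the $L(\kappa,L')$ with $\ve(L')=n$. For a string $\{\kappa,\kappa-\alpha\}$, block $n$ consists of
\[\text{\emph{upper} simples }L=L(\kappa,L'),\ \ve(L')=n;\qquad\text{\emph{lower} simples }S=L(\kappa-\alpha,L''),\ \ve(L'')=n-1.\]
Let $\cB$ be the subquotient of $\cC$ attached to a string of length two. It is a categorical representation of $\fsl_2$. In $\cB$ we have $[S]=[L'']\otimes v_{\kappa-\alpha}$. We write $\Delta=\Delta_\kappa L'$ for the standard object with head $L$.

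\begin{Lemma}\label{lem:string}
The following hold in $\cB$, for objects of block $n$.
\begin{enumerate}
\item All composition factors of $\Delta_\kappa L'$ and $\nabla_\kappa L'$ lie in blocks of index at most $n$.
\item $\ve(S)=n$, and $\ve(L)=n-1$ if $n\ge1$.
\item In the layer of block $n$, put the lower simples first and shift them by $k\ge1$. The simple objects of this perverse heart are the $\Delta$ and the $S[k]$.
\item Suppose that $n\ge1$ and that the block has an upper simple. In its layer, put the upper simples first and shift the lower ones by $1$. The simple objects of this perverse heart are the $L$, and objects $S'[1]$ where $S'$ has the class of some $\Delta$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We have $e^m(u\otimes v_\kappa)=e^mu\otimes v_\kappa$ and
\[e^m(u\otimes v_{\kappa-\alpha})=e^mu\otimes v_{\kappa-\alpha}+m\,e^{m-1}u\otimes v_\kappa.\]
So $\ve(S)=n$, and $\Delta_\kappa L'$ and $\nabla_\kappa L'$ are killed by $\sE^{n+1}$. This proves (1).

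By (1) for $n=0$, the vector $[\tilde e^nL']\otimes v_\kappa$ is the class of a simple object $L_0$. By (C1), it is the only composition factor of $\sE^n\Delta$. If $n\ge1$, it is also the only composition factor of $\sE^nS$, for $S=L(\kappa-\alpha,\tilde eL')$. If $\ve(L)=n$, then $\tilde e^nL=L_0=\tilde e^nS$, which is impossible. So $e^n[L]=0$. Writing $[L]=[L']\otimes v_\kappa+u\otimes v_{\kappa-\alpha}$, we get $ne^{n-1}u=-e^n[L']\ne0$. Hence $\ve(L)=n-1$, which proves (2).

We have $\Hom^*(\Delta,S)=0$ in $D^b(\cB)$. This remains true modulo the earlier blocks, because by (1) they are preserved by the projection of $D^b(\cB)$ onto the image of $\Delta_\kappa$. Also $\Hom(S[j],\Delta)=0$ in the layer for $j\ge1$. So $\Delta$ lies in the heart in (3) and has no subobject or quotient $S[k]$. This proves (3).

By (2), if we put the upper simples first in every block then $\ve$ is nondecreasing. By (C2), $\Theta(\cB_{s\mu})$ therefore induces a shift of the heart in (4). Given $L'$, (C2) for $\cC'$ provides a simple $L''$ with $\dot s[L'']=\pm[L']$ modulo simples with smaller $\ve$. Then $\Theta L(\kappa-\alpha,L'')$ is simple in $\Theta(\cB_{s\mu})$, and its class is $\pm[\Delta]$ modulo earlier blocks. As $e^n[\Delta]\ne0$, it is one of the simples attached to lower simples of the block. Finally, $L'\mapsto\tilde eL'$ is a bijection from the upper to the lower simples of the block, since the weight and $\ve$ determine the length of a crystal string. So we have found all of them. The sign in (4) is correct because $S'$ and $\Delta$ both have positive coefficients on the lower simples.
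\end{proof}

\subsection{Filling a disc}\label{sec:disc}
Fix $x^*=x_0+\ii\xi\in\cT$. We use the rectangle and the map
\[B=\{|\re t|\le R,\ 0\le\im t\le H\},\qquad\gamma(t)=x_0+t\xi+(t^2+1)u.\]
We choose first $H$ large, then $R$ large, and then $u\in\fh_\RR$ small and generic. Then $\gamma(\ii)=x^*$, and $\im\gamma(t)/\im t$ lies in a compact subset of $C$. The real segment runs from $-C$ to $C$ and crosses each root hyperplane once, transversally. The crossing points lie on one hyperplane only and are generic in the sense of Section \ref{sec:strings}. Let $B^\circ$ be $B$ with these points removed.

\begin{Proposition}\label{prop:disc}
For large $M$, the family $Z_{\gamma(t)}$ has a lift over $B^\circ$ which is standard at $t=R$. It equals $\sigma^\infty$ for $\im t\ge h'/M$, where $h'$ does not depend on $M$.
\end{Proposition}

\begin{proof}
By Proposition \ref{prop:wall} and the remarks after it, the slicings of $\sigma'$ are at bounded distance from the standard ones on $\gamma(B^\circ)$. So Lemma \ref{lem:gap} gives $h'$ and the lift $\sigma^\infty$ for $\im t\ge h'/M$. We must cover the strip $0\le\im t\le h'/M$, on which $M\im\gamma(t)$ is bounded.

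By transport we may work near a piece of the real curve which lies in $\ol C$ and meets at most one wall, at a point $p\in C_i$. We keep the notation $x$ for the transported point. Put $\alpha=\alpha_i(x)$ and $y=M\alpha$. Below, $a>0$ and $b$ denote constants independent of $M$. All model phases will be bounded, so only finitely many hearts occur.

\smallskip
\emph{Step 1: the region $\re y\ge R_1$.} Filter by $\kappa=\kappa_r$, in any order refining the dominance order, with model phases $M\im\kappa(x)/\pi$. Let $X$ be the perverse simple attached to $L(\kappa,L')$. By \eqref{eq:recipe}, its class is $\pm[L']\otimes v_\kappa$ plus multiples of vectors $[L'']\otimes v_{\kappa'}$ with $\kappa'<\kappa$. By \eqref{eq:factor} and (Z2), the leading term has the model phase up to an error $O(1/R_1)+O(1/M)$.

If $\kappa'\ne\kappa-\alpha_i$, then $\kappa-\kappa'$ involves another simple root. The corresponding term has relative size $O(M^be^{-aM})$. If $\kappa'=\kappa-\alpha_i$, the term comes from a truncation of the cone of $\Delta_\kappa L'\to\nabla_\kappa L'$ in $D^b(\cB)$. Then $\ve(L'')<\ve(L')$ by Lemma \ref{lem:string}(1), while $m_{\kappa'}$ has only a simple pole at $p$. So the relative size is $O(e^{-R_1})$.

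Fix $R_1$ large. For large $M$, Lemma \ref{lem:model} gives a lift over this region, which is standard at its real points. This step allows either sign of $\im y$.

\smallskip
\emph{Step 2: the region $|\re y|\le2R_1$, $y\ne0$.} We transport from the side of the wall for which $\im y\ge0$. Filter by strings and then by blocks. Consider block $n$ of a string with highest weight $\kappa$, and divide central charges by the factor $\alpha^{-n}e^{M\kappa(x)}$. We add the phase of this factor to all the model phases below.

For a string of length one, each simple has charge $A+O(\alpha)$ with $A>0$, and we give the block model phase $0$. For a string of length two, \eqref{eq:factor} gives
\begin{equation}\label{eq:three}
\Delta\mapsto A+O(\alpha),\qquad S\mapsto A'e^{-y}+O(\alpha),\qquad L\mapsto A(1-e^{-y})+O(\alpha),
\end{equation}
where $A,A'>0$ depend on the object, and $n\ge1$ in the last formula. To check the last formula, write $[L]=[L']\otimes v_\kappa+u\otimes v_{\kappa-\alpha}$ as before. By Lemma \ref{lem:charge} for $\cC'$ and for $V_r$, the leading term is
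\[\frac{m_\kappa(p)}{n!}\,\chi_p\big(e^n[L']+e^{-y}\,n\,e^{n-1}u\big),\]
and we saw that $ne^{n-1}u=-e^n[L']$.

Put $\theta=\im y/\pi$. We give $\Delta$ the model phase $0$ and $S$ the model phase $-\theta$. This settles the blocks with only one kind of simple. For the other blocks we use the hearts of Lemma \ref{lem:string}(3) if $\theta\ge1$. If $\theta\le1$, we also give $L$ the model phase $\theta_L=\arg(1-e^{-y})/\pi\in[0,1-\theta]$, and we use the following hearts and their shifts:
\[\begin{array}{c|ccc}
\phi&(\theta_L-1,-\theta)&(-\theta,0)&(0,\theta_L)\\\hline
\text{simples}&S,\ L&\Delta,\ S[1]&L,\ S'[1]
\end{array}\]
The second is the tilt of the first with torsion-free class generated by the $S$. The third is the tilt with torsion class generated by the $L$. So the hearts increase with $\phi$, and the two prescriptions agree at $\theta=1$. Thus Lemma \ref{lem:model}(1) holds.

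We check Lemma \ref{lem:model}(2). For $\theta\le1$ we have $\alpha/(1-e^{-y})=O(1/M)$. So the errors in \eqref{eq:three}, and the contributions of earlier blocks of the same string, have relative size $O(1/M)$. If $|y|\ge1/N$, earlier strings contribute $O(M^be^{-aM})$.

If $|y|<1/N$, the middle interval of the table is too short to be used. By Lemma \ref{lem:string}(2), the heart on each string is then compatible with the filtration by $\ve$. Apply \eqref{eq:recipe} to the filtration by strings. The functors $j_{l!}$ and $j_l^!$ commute with $\sE$, because $\sE$ and its adjoints preserve this filtration. So if a perverse simple is killed by $\sE^{m+1}$ in its own string, then its components in earlier strings are killed by $\sE^{m+1}$ too. By \eqref{eq:three}, such a component has charge $O(M|\alpha|^{-m}e^{M\kappa'(p)})$ before normalisation, with $\kappa'(p)<\kappa(p)$. Taking $m$ minimal, we again get relative size $O(M^be^{-aM})$. Hence Lemma \ref{lem:model} gives a lift for large $M$, which is standard for real $y>0$.

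\smallskip
\emph{Step 3: patching.} The lift of Step 2 agrees with that of Proposition \ref{prop:wall} near $p$. So it is the transported standard lift for real $y<0$. Consecutive regions have connected overlaps containing real points, and therefore the lifts patch to one lift over the strip.

At $t=R+\ii h'/M$ the perversity in Step 1 is strictly decreasing in $\kappa$. The truncations in \eqref{eq:recipe} vanish, and the simples are shifts of the $\Delta_\kappa L'$. Since $\sigma'$ is nearly standard there, this is also a heart of $\sigma^\infty$. The two lifts thus agree at this point, and hence along the segment $\im t=h'/M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}(1)]
Choose $M_1>\max(M_0,h')$ as in Proposition \ref{prop:disc}. Remove from $B$ half-discs of small radius $\delta$ around the crossing points, and call the result $B_\delta$. We construct a lift over $[M_0,M_1]\times\partial B_\delta$.

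Along the bottom we use transported standard lifts and Proposition \ref{prop:wall}. For the other three edges, note that if $\bk'<\bk$ then
\[\sum_jc_j(\kappa_j-\kappa'_j)=\sum_{j\ge2}(c_j-c_{j-1})\sum_{l\ge j}(\kappa_l-\kappa'_l)\]
is a nonnegative combination of simple roots, with some coefficient at least $\min_j(c_j-c_{j-1})$. So Lemma \ref{lem:delta}(2) holds on the top edge if $H$ is large, and Lemma \ref{lem:delta}(1) holds on the right edge if $R$ is large. The same is true on the left edge after transport from $-C$ to $C$. These choices of $H$ and $R$ work for all $M\ge M_0$, so they can be made before $M_1$ is chosen.

At $M=M_1$ each of these lifts agrees with the lift of Proposition \ref{prop:disc} at a real point, and hence everywhere. It follows that they agree with each other at the corners for all $M$. By Corollary \ref{cor:cont}, the lift extends to $[M_0,M_1]\times B_\delta$.

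Take $t=\ii$. We have shown that for every $x^*\in\cT$ the path $M\mapsto Z_{x^*}$ can be lifted from $\sigma^\infty$ down to $M=M_0$. Lifts of a continuous family of paths vary continuously, so we obtain a lift over $\cT$ at $M=M_0$. It agrees with the lift over the interior of $B_\delta$, which is standard at $t=R$. So it extends the standard lift.
\end{proof}

\section{Irreducible representations}\label{sec:5}

Let $\la=\sum_j\omega_j$. Write $D=D^b(\cC_\mu)$ and $\ol D=D^b(\cL(\la)_\mu)$, and write $\ol Z$ for the charge \eqref{eq:BKK}. Let $\sigma$ be the lift over $\cT$ constructed in Section \ref{sec:4}. For small $z>0$, let $\sigma_x^z$ be $\sigma_{zx}$ rescaled to have central charge
\[Z^z_x=z^{\hgt(\la-\mu)}Z_{zx}.\]

\subsection{A uniform estimate}
Define the \emph{level} of a simple $L\in\cC$ to be $k(L)=\hgt(\la-\la_L)$. By (C1), the longest words with $\sE_\bi L\ne0$ have length $\hgt(\la_L-\mu)$. One of them begins with $\ve_i(L)$ letters $i$. So \eqref{eq:psi} shows that $z^{-k(L)}Z_x^z(L)$ converges as $z\to0$, locally uniformly on $\hreg$. The limit is homogeneous of degree $-\hgt(\la_L-\mu)$ and satisfies (Z1) and (Z2). The simples of level $0$ are those which survive in $\cL(\la)$, and $Z^z\to\ol Z\circ q$.

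\begin{Lemma}\label{lem:uniform}
Let $\ell_k(X)$ count the composition factors of $H^*(X)$ of level at most $k$. Then
\[z^k\ell_k(X)\le K|Z_x^z(X)|\]
for all $k$, all small $z$ and all $\sigma_x^z$-semistable $X$. The constant $K$ is locally uniform in $x\in\cT\cup C$.
\end{Lemma}

\begin{proof}
Near $C$ this is clear from the standard heart. Given $x^*\in\cT$, take $\gamma$ as in Section \ref{sec:disc}, but on the upper half-disc of large radius $R$. Remove half-discs of small radius $\delta$ around the crossing points. We choose $z$ small after $R$ and $\delta$, and we describe $\sigma^z$ on the boundary using Lemma \ref{lem:model}.

On the large arc, $\gamma(t)/t$ is close to $\xi\in C$. Filter by decreasing level, with model phases $-\hgt(\la_L-\mu)\arg t/\pi$. On the real segments use the transported standard hearts. On a small arc, after transport, filter by decreasing level and then by increasing $\ve_i$, with model phases $-\ve_i(L)\arg\alpha_i/\pi$. In each case Lemma \ref{lem:model}(2) follows from the asymptotics above. Each lift agrees with $\sigma^z$ at a real point, hence everywhere.

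Up to shift, only finitely many simple objects occur in these hearts. Transport respects the filtration by level, by (C1) and (C2). So the simple object attached to $L$ has composition factors of level at least $k(L)$, and its charge has modulus comparable with $z^{k(L)}$. By \eqref{eq:sector} the estimate holds on the boundary, and by Lemma \ref{lem:max} it holds at $x^*$. The same choices work for all points near $x^*$.
\end{proof}

\subsection{Passing to the quotient}
Fix a segment $x(s)$, $0\le s\le1$, from a point of $C$ to a point of $\cT$, and write $\sigma^z_s$ for $\sigma^z_{x(s)}$. By Lemma \ref{lem:uniform} we have $|\partial_sZ^z_s(X)|\le K'|Z^z_s(X)|$ for semistable $X$. By (S1), phases and logarithms of masses are then Lipschitz in $s$, uniformly in $z$.

We let $z\to0$ along sequences, and pass freely to subsequences. A sequence of objects $X=X_z$ is \emph{bounded} if its cohomology has bounded length and lies in a bounded range of degrees. Its \emph{HN measure} at $s$ is $\sum_j|Z_s^z(X_j)|\delta_{\phi_j}$, summed over the HN factors. These measures have bounded mass and support, and they tend to $0$ if $qX=0$. Conversely, Lemma \ref{lem:uniform} gives
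\begin{equation}\label{eq:light}
\ell(qY)\le K\,m_0(Y)\qquad\text{for all }Y\in D.
\end{equation}
In particular an object of small mass is killed by $q$.

Let $q_*$ be the derived right adjoint of $q$. If $Y\in\ol D$ is bounded and $d$ is large, then $\tau^{\le d}q_*Y$ is bounded, its image under $q$ is $Y$, and
\begin{equation}\label{eq:adj}
\Hom(A,\tau^{\le d}q_*Y)=\Hom(qA,Y)\qquad\text{for }A\in D^{\le d}.
\end{equation}
Consequently, if $X$ is bounded, a triangle $Y_1\to qX\to Y_2$ of bounded objects is the image of a triangle $X_1\to X\to X_2$ of bounded objects. Any map $A\to X$ with $A\in D^{\le d}$ and $qA\to Y_2$ zero factors through $X_1$. The left adjoint gives dual statements.

\begin{proof}[Proof of Theorem \ref{thm:2}(2)]
It suffices to lift $\ol Z$ along every segment as above, from a fixed point of $C$. Consider the following statement.
\begin{itemize}
\item[$(*_s)$] $\ol Z$ has a lift $\ol\sigma$ over $[0,s]$, standard at $0$. If $X$ is bounded and $qX\in\ol\cP_s[a,b]$, then every limit of the HN measures of $X$ at $s$ is supported in $[a,b]$.
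\end{itemize}
It holds for $s=0$. Assume $(*_s)$. If $qX$ is $\ol\sigma_s$-semistable, the mass of $X$ tends to $|\ol Z_s(qX)|$. By \eqref{eq:light} we get $\ell\le K|\ol Z_s|$ on $\ol\sigma_s$-semistable objects. Put $\eta=1/100$. By (S1) there is $s_0>0$, independent of $s$, such that $\ol\sigma$ extends to $[0,s+s_0]$, and the phases of $\ol\sigma$ and of $\sigma^z$ move by less than $\eta$ on $[s,s+s_0]$. We prove $(*_{s'})$ for $s'$ in this interval. From now on all phases and measures are taken at $s'$.

By (S3), $m_\tau$ at $s'$ is at most a constant times $e^{|\tau|\eta}$ times $m_\tau$ at $s$. Taking limits in $z$ and then letting $\tau\to\pm\infty$, we obtain an approximate statement:
\begin{equation}\label{eq:approx}
\text{if $X$ is bounded and $qX\in\ol\cP[a,b]$, then limit measures lie in $[a-2\eta,b+2\eta]$.}
\end{equation}
In the same way, by lifting HN filtrations, the exact statement for $X$ follows from the exact statement for bounded lifts of the HN factors of $qX$. So assume that $qX$ is semistable of a fixed class and of phase $\phi$. We use induction on $|\ol Z(qX)|$, which takes a discrete set of values.

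Let $\nu$ be a limit measure, and suppose that it is not concentrated at $\phi$. Since $\int e^{\ii\pi\theta}d\nu(\theta)=\ol Z(qX)$, it has mass on both sides of $\phi$. Choose $a\in(\phi,\phi+2\eta)$ such that $\nu$ has mass above $a$. Let
\[A\to X\to A',\qquad A\in\cP^z(>a),\quad A'\in\cP^z(\le a)\]
be the truncation triangle. The masses of $A$ and $A'$ are bounded away from $0$. Their cohomology lies in a bounded range of degrees, and $qA$ and $qA'$ are bounded by \eqref{eq:light}.

Suppose that the lowest HN factor $Y$ of $qA$ has phase at most $\phi-3\eta$. The map $A\to\tau^{\le d}q_*Y$ given by \eqref{eq:adj} factors through the part of the target with phases greater than $a$. By \eqref{eq:approx} this part has small mass, so it is killed by $q$. This contradicts $Y\ne0$. Hence $qA\in\ol\cP(>\phi-3\eta)$, and dually $qA'\in\ol\cP(<\phi+5\eta)$. As $qX\in\ol\cP(\phi)$, the triangle now gives
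\[qA\in\ol\cP(\phi-3\eta,\phi],\qquad qA'\in\ol\cP[\phi,\phi+5\eta).\]

Suppose that $qA'\ne0$. The charges of the HN factors of $qA$ and $qA'$ lie in an acute sector and add up to $\ol Z(qX)$. So the induction hypothesis applies to the factors of $qA$. The map $A\to X$ factors through a bounded object $X_1$ with $qX_1=qA$, and the limit measures of $X_1$ are supported in $(-\infty,\phi]$. Truncating $A\to X_1\to X$ shows that $A$ is a direct summand of the part of $X_1$ with phases greater than $a$. So the mass of $A$ tends to $0$, a contradiction.

If $qA'=0$, then dually $X\to A'$ factors through a bounded object killed by $q$. So the mass of $A'$ tends to $0$, which is again a contradiction. This proves $(*_{s'})$, and after finitely many steps $(*_1)$.
\end{proof}

\subsection{The action of regular elements}
An element $w\in W$ is \emph{regular} if it has an eigenvector in $\hreg$. The long cycle in $S_n$ is regular, with eigenvalue $e^{2\pi\ii/n}$, so the next theorem contains Corollary \ref{cor:cycle}.

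\begin{Theorem}\label{thm:regular}
Let $\la$ be a sum of minuscule weights lying in the root lattice. Suppose that $wx=e^{2\pi\ii/d}x$ with $x\in\hreg$, and let $\cP$ be the slicing of $D^b(\cL(\la)_0)$ at a point $\tilde x\in\widetilde\fh$ over $x$. Then there is a composite $\Theta$ of Rickard complexes and their inverses which induces $w$ on $L(\la)_0$ and satisfies
\[\Theta\big(\cP(\phi)\big)=\cP\big(\phi+2\hgt(\la)/d\big)\qquad\text{for all }\phi\in\RR.\]
In particular $\Theta$ permutes the stable objects, and $w$ permutes their classes.
\end{Theorem}

\begin{proof}
Every path between real chambers is homotopic to a sequence of half-turns. In weight zero, Proposition \ref{prop:wall} involves no rotation. So for each lift $\tilde w$ of $w$ to $\widetilde\fh$ there is a composite $\Theta$ inducing $w$ such that $\sigma_{\tilde w\tilde x}=\Theta\sigma_{\tilde x}$ for all $\tilde x$. Choose $\tilde w$ so that $\tilde w\tilde x$ is the endpoint of the lift of the path $e^{2\pi\ii s/d}x$, $0\le s\le1$. The charge \eqref{eq:BKK} is homogeneous of degree $-\hgt(\la)$. Hence $\sigma_{\tilde w\tilde x}$ is the rotation of $\sigma_{\tilde x}$ by $-2\pi\ii\hgt(\la)/d$.
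\end{proof}

\begin{Example}\label{ex:sl3}
Let $\fg=\fsl_3$ and $\la=(2,1)$, the first shape which is not a rectangle. Then $\cL(\la)_0$ is the category of modules over the zigzag algebra of type $A_2$. Its simple objects have charges
\[Z(L_1)=\frac1{\alpha_1(\alpha_1+\alpha_2)},\qquad Z(L_2)=\frac1{\alpha_2(\alpha_1+\alpha_2)}.\]
At an eigenvector of the long cycle these have equal length and meet at an angle of $2\pi/3$. Up to shift there are three stable objects: $L_1$, $L_2$ and one non-split extension of them. The long cycle does not permute the basis $[L_1],[L_2]$, even up to sign, but it permutes $[L_1]$, $[L_2]$ and $-[L_1]-[L_2]$ cyclically. The vector containing the lower-order term of \cite{GY} is, up to sign, the class of the third stable object.
\end{Example}

\end{document}
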